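\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RHom}{R\mathrm{Hom}}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}

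\title{A Jacobian Criterion for Singular Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.} We study spaces of maps from the Fargues--Fontaine curve to a quotient stack $[Z/H]$, where $Z$ has arbitrary singularities. We impose a slope condition on the tangent complex, which for smooth $Z$ is the condition in the Jacobian criterion of Fargues--Scholze and Hamann. Under this condition the constant sheaf is universally locally acyclic, an intersection complex exists, and its stalks are those of the classical arc space of $Z$. The condition is vacuous when $H$ has a dense orbit, so the result covers all affine spherical varieties. The proof constructs a category of constructible sheaves, stable under the six operations, on spaces of jets along moving divisors of the curve.

\tableofcontents

\section*{Notation and Conventions}
\begin{enumerate}
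\item $E$ is a finite extension of $\bb{Q}_p$ with uniformizer $\pi$, and $\bb{W}(-)$ denotes ramified Witt vectors for $\mc{O}_E$. The coefficient ring $\Lambda$ is a finite field of characteristic $\ell\neq p$.
\item We fix an algebraically closed perfectoid field $F$ over the residue field of $E$, and $K$ denotes a variable algebraically closed perfectoid extension of $F$. For $S$ affinoid perfectoid over $F$, the algebraic Fargues--Fontaine curve is $X_S$.
\item We use the formalism of \cite{Ecod,FS}. A map of $v$-stacks is \emph{admissible} if it is compactifiable, representable in locally spatial diamonds, and locally of finite $\mathrm{dim.trg}$. For $v$-stacks, \emph{smooth} means $\ell$-cohomologically smooth and \emph{dimension} means $\ell$-dimension. Smoothness of an admissible map is $v$-local on the target, and descends along smooth surjections onto the source \cite[Lemma~3.8]{Ham}.
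\item We write $\D(Y)=\D_{\text{\'et}}(Y,\Lambda)$. All functors are derived, $\omega$ is the dualizing complex, $\DD$ is Verdier duality, and Tate twists are trivialized. ULA means universally locally acyclic. A complex is \emph{lisse} if it is bounded with finite locally constant cohomology sheaves.
\item A \emph{stratification} is a finite partition into locally closed subdiamonds $\Sigma_1,\Sigma_2,\ldots$ such that each $\Sigma_1\cup\cdots\cup\Sigma_i$ is open. Hypercovers are semisimplicial. \emph{Clopen} means open and closed.
\end{enumerate}

\section{Introduction}
Many of the moduli spaces in the Fargues--Scholze program \cite{FS} are spaces of maps from the curve to a quotient stack. Let $H$ be a linear algebraic group over $E$. Let $Z$ be a quasi-projective $E$-scheme with an action of $H$ and an $H$-linearized ample line bundle; for example, $Z$ can be any affine $H$-scheme of finite type.

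\begin{definition}
Put $\mc{X}=[Z/H]$. We write $\mc{M}\to\Spd F$ for the $v$-stack sending $S$ to the groupoid of maps $X_S\to\mc{X}$. For a scheme $N$ over $X_S$, we write $\mc{M}_N\to S$ for its space of sections.
\end{definition}

A geometric point $s\colon X_K\to\mc{X}$ has a tangent complex $T_s:=\sHom(Ls^*\bb{L}_{\mc{X}/E},\mc{O}_{X_K})$, whose cohomology sheaves $H^i(T_s)$ are coherent sheaves on $X_K$. We define $T_s$ similarly for sections of $N$. If the target is smooth, this complex controls the geometry of the space of maps.

\begin{theorem}[{\cite[Theorem~IV.4.2]{FS}, \cite[Theorems~1.3 and 1.8]{Ham}}]\label{thm:jac}
If $N\to X_S$ is smooth and quasi-projective, then the locus $\mc{M}_N^{\mathrm{sm}}\subset\mc{M}_N$ where $T_s$ has positive slopes is open, and smooth over $S$. If $Z$ is smooth, then the locus $\mc{M}^{\mathrm{sm}}\subset\mc{M}$ where the torsion-free quotient of $H^0(T_s)$ has positive slopes is open, and smooth over $F$.
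\end{theorem}

The targets needed for Eisenstein series and periods are usually singular. Examples are the affine closure of $G/U$, which defines Drinfeld's compactification \cite{BG}, reductive monoids \cite{BNS}, and general affine spherical varieties \cite{SW}. Theorem \ref{thm:jac} handles Drinfeld's compactification for $\GL_2$ because the target happens to be smooth in that case.

Over an algebraic curve, a singular target causes no foundational trouble. The space of maps is locally of finite type, so one replaces the constant sheaf by the intersection complex, and the stalks of this complex produce local $L$-factors. For diamonds there is no comparable theory beyond the case of rigid spaces \cite{BH}. The constant sheaf need not be ULA over a point, and there is no general construction of intermediate extensions.

The closest earlier result is due to Hamann, Hansen and Scholze \cite{HHS}. They prove that the $!$- and $*$-extensions of the normalized constant sheaf from $\Bun_P$ to Drinfeld's compactification are ULA over the stack of Levi bundles, using the contracting $\bb{G}_m$-action on Zastava spaces. They also point out that the intersection complex is not available for general reasons, and they announce a direct construction in that example.

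Our aim is to treat all singular targets at once. Fix a closed $H$-stable subscheme $\partial\subset Z$, possibly empty, and let $\mc{X}^\circ\subset\mc{X}$ be the part of the smooth locus lying outside $[\partial/H]$. If $s$ sends the generic point into $\mc{X}^\circ$, then $H^1(T_s)$ is a torsion sheaf, and we put
\[ d(s):=\deg H^1(T_s)+\deg s^{-1}([\partial/H]). \]

\begin{definition}\label{def:plus}
Let $\mc{M}^+\subset\mc{M}$ be the substack whose geometric points are the maps $s$ which send the generic point into $\mc{X}^\circ$, and for which all slopes of the torsion-free quotient of $H^0(T_s)$ exceed $3d(s)$. This quotient is allowed to be zero.
\end{definition}

We also need the classical local invariant. Let $C\supset E$ be algebraically closed, and let $\gamma\colon\Spec C[[\tau]]\to\mc{X}$ be an arc with generic point in $\mc{X}^\circ$. Lift $\gamma$ to a smooth chart, and let $\widehat{\mc{L}}_\gamma$ be the formal neighborhood of the lift in the arc space. By Grinberg--Kazhdan and Drinfeld \cite{GK,Dr}, there is a pointed $C$-scheme $(\mathsf{R},y)$ of finite type with
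\begin{equation}\label{eq:model}
\widehat{\mc{L}}_\gamma\times\widehat{\bb{A}}^\infty\simeq\widehat{\mathsf{R}}_y\times\widehat{\bb{A}}^\infty .
\end{equation}
The left side does not depend on the chart. By the proof of \cite[Proposition~1.2]{BNS}, any two such models become \'etale locally isomorphic after multiplying by affine spaces. Hence the stalk $\IC_\gamma:=\IC(\mathsf{R},\Lambda)_y$ is a graded vector space which is well defined up to shift.

We can now state the main result. Intersection complexes on Artin $v$-stacks are defined in \S\ref{subsec:IC} by the usual support conditions.

\begin{theorem}\label{thm:main}
The stack $\mc{M}$ is an Artin $v$-stack, and $\mc{M}^+$ is an open substack with the following properties.
\begin{enumerate}
\item The constant sheaf on $\mc{M}^+$ is ULA over $F$. So are $j_!\Lambda$ and $j_*\Lambda$, where $j$ is the inclusion of the open substack of maps which avoid $[\partial/H]$.
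\item There is a unique intersection complex $\IC$ on $\mc{M}^+$ extending $\Lambda[\dim]$ on the smooth locus. It is ULA over $F$, and its Verdier dual is the intersection complex extending $\omega[-\dim]$.
\item Let $s\colon X_K\to\mc{X}$ be a point of $\mc{M}^+$, and let $x_1,\ldots,x_k$ be the points where $s$ leaves $\mc{X}^\circ$. In each $\widehat{\mc{O}}_{X_K,x_i}$ choose a uniformizer and a coefficient field containing $E$, and let $\gamma_i$ be the resulting arc. Then, up to shift,
\[ \IC_s\simeq\IC_{\gamma_1}\otimes\cdots\otimes\IC_{\gamma_k}. \]
\end{enumerate}
\end{theorem}

\begin{remark}
If $Z$ is smooth and $\partial$ is empty, then $d(s)=0$ and $\mc{M}^+=\mc{M}^{\mathrm{sm}}$. Some positivity is necessary: for $\mc{X}=\bb{A}^1$ we have $\mc{M}=\underline{E}$, whose constant sheaf is not ULA. We do not know whether the factor $3$ is optimal. Our local acyclicity statements are over $F$, so they do not contain the relative statement of \cite{HHS}.
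\end{remark}

\begin{remark}
The ring $\widehat{\mc{O}}_{X_K,x}$ is a copy of $B^+_{\mathrm{dR}}$, and its coefficient fields are discontinuous. Thus the choices in (3) do not give a morphism between the two kinds of arc space.
\end{remark}

The proof has three parts. First, Drinfeld's form of Newton's method \cite{Dr}, together with Theorem \ref{thm:jac}, shows that $\mc{M}^+$ has smooth charts which are smooth over products of \emph{local models}. These classify a divisor $D$ and a map from a thickening of $D$ to an affine scheme.

Second, we develop constructible sheaves on local models. We have no resolution of singularities for these diamonds. We show instead that each of them has a $v$-cover by a smooth local model, which is in general neither proper nor generically finite. This is enough, because local acyclicity descends along arbitrary $v$-hypercovers of the source. Deducing finiteness from non-proper covers and cohomological descent is an idea of Gabber \cite{ILO}. The covers come from N\'eron--Popescu desingularization over products of points, in the spirit of Hamann's approximation of the curve by normal varieties \cite[\S5]{Ham} and of Tang's slicing criterion \cite{Tang}.

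Third, we work throughout in a family which degenerates a disc in the Fargues--Fontaine curve to an ordinary rigid disc. This gives the comparison of stalks. Interpolating families were used to compare Hecke categories by Bando \cite{Ban}, and a different deformation to the normal cone appears in \cite[\S IV.4]{FS}.

In \S2 we review ULA sheaves and define intersection complexes. Local models are introduced in \S3, and their sheaf theory is developed in \S4. In \S5 we prove Theorem \ref{thm:main} and give applications. The desingularization argument is postponed to \S6.

\section{Review of ULA Sheaves}
\subsection{Descent on the Source}
Let $f\colon Y\to S$ be an admissible map of locally spatial diamonds, and let $\DD$ be duality relative to $S$. We use the following facts from \cite[\S IV.2]{FS}.
\begin{enumerate}
\item[(U1)] ULA objects form a thick subcategory. They are preserved by base change, proper pushforward, $\boxtimes$ and $\DD$. The condition is smooth local on $Y$. If $S$ is smooth over $F$, then objects which are ULA over $S$ are ULA over $F$.
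\item[(U2)] If $A$ is ULA, then $A\simeq\DD\DD A$ and the formation of $\DD A$ commutes with base change. Moreover, $\DD B\boxtimes\DD A\simeq\DD(B\boxtimes A)$ for every complex $B$ on an admissible $S$-space.
\item[(U3)] $A$ is ULA if and only if $\DD A\boxtimes A\to\sHom(p_1^*A,p_2^!A)$ is an isomorphism on $Y\times_SY$.
\end{enumerate}
Locality on the source for smooth covers, in an abstract setting, is discussed in \cite{HM}. In the next statement there is no condition on the covering maps.

\begin{proposition}\label{prop:descent}
Let $a_\bullet\colon T_\bullet\to Y$ be a $v$-hypercover by admissible $S$-spaces, and let $A\in\D(Y)$.
\begin{enumerate}
\item If every $a_k^*A$ is ULA over $S$, then so is $A$.
\item Suppose that $Y$ is admissible of finite $\mathrm{dim.trg}$ over $F$, and that $A$ is bounded and ULA over $F$. Then $A$ lies in the thick subcategory generated by the $a_{k*}a_k^*A$.
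\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $T$ be an admissible $S$-space, $B\in\D(T)$ and $\mc{K}\in\D(Y\times_ST)$. Applying $p_{2!}(p_1^*A\otimes-)$ and then the evaluation map $f_!(A\otimes\DD A)\to\Lambda$ gives
\[ \theta\colon\RHom(\mc{K},\DD A\boxtimes B)\longrightarrow\RHom\bigl(p_{2!}(p_1^*A\otimes\mc{K}),B\bigr). \]
By base change for $p_{2!}$, this map is compatible with pullback in $T$. By adjunction it is obtained by applying $\RHom(\mc{K},-)$ to $\DD A\boxtimes B\to\sHom(p_1^*A,p_2^!B)$. If $B$ is ULA, the latter is the map $\DD A\boxtimes\DD\DD B\to\DD(A\boxtimes\DD B)$, which is an isomorphism by (U2).

Now take $T=Y$ and $B=A$. By $v$-hyperdescent \cite[\S17]{Ecod} on $Y\times_SY$ and on $Y$, the map $\theta$ is the limit of the corresponding maps for $(T_k,a_k^*A)$. It is therefore an isomorphism for all $\mc{K}$, and we conclude by (U3).

(2) Here duality is over $F$. Since $R\Gamma_c$ has finite cohomological dimension, $\DD A$ is bounded below. By (U2), $\RHom(\mc{K},A)=R\Gamma_c(Y,\mc{K}\otimes\DD A)^\vee$. Hence there is a $c$ such that $\mathrm{Hom}(\mc{K},A)=0$ for all $\mc{K}\in\D^{\geq c}$.

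We have $A=\mathrm{Tot}\,a_{\bullet*}a_\bullet^*A$, and the $a_{k*}$ are left $t$-exact. For large $n$ the fiber of $A\to\mathrm{Tot}_{\leq n}$ thus lies in $\D^{\geq c}$, and maps to $A$ by zero. So $A$ is a summand of the finite limit $\mathrm{Tot}_{\leq n}$.
\end{proof}

\subsection{Intersection Complexes}\label{subsec:IC}
For an Artin $v$-stack $Y$ over $F$, let $Y^{\reg}$ be the largest smooth open substack. Its formation commutes with smooth pullback.

\begin{definition}\label{def:IC}
Let $Y$ be admissible over $F$. An \emph{intersection complex} on $Y$ is a ULA object $A$ with the following property. Locally on $Y$, there are a stratification with smooth strata of pure dimension, and a dense smooth open union of strata $U$, such that:
\begin{enumerate}
\item $A|_U\simeq L[\dim U]$ for a local system $L$ of rank one;
\item on each stratum $\Sigma$ outside $U$, both $A$ and $\DD A$ lie in degrees $<-\dim\Sigma$.
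\end{enumerate}
On an Artin $v$-stack, we ask that $g^*A[\dim g]$ be an intersection complex for some smooth atlas $g$ by an admissible space.
\end{definition}

Intersection complexes are preserved by $\DD$, by shifted smooth pullback, and by $\boxtimes$. If $\mathsf{R}$ is a separated scheme of finite type over an untilt of $F$, then the analytification of its intersection complex is an intersection complex. Indeed, analytification sends constructible complexes to ULA complexes and commutes with duality, by \cite[Proposition~IV.2.30]{FS} and its proof.

Two stratifications of a diamond need not have a common refinement with smooth strata, so uniqueness requires an argument.

\begin{lemma}\label{lem:unique}
If $A,A'$ are intersection complexes on an Artin $v$-stack $Y$, then restriction to $Y^{\reg}$ induces isomorphisms on $\mathrm{Ext}^i(A,A')$ for $i\leq0$. If a smooth atlas of $Y$ carries an intersection complex with $L$ trivial, then $Y$ carries a unique intersection complex $\IC_Y$ extending $\Lambda[\dim]$ on $Y^{\reg}$.
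\end{lemma}
\begin{proof}
We begin with two observations. Let $\Sigma\neq\emptyset$ be smooth of pure dimension $n$. For a sheaf $\mc{F}$ we have $H^i_c(\Sigma,\mc{F})^\vee=\mathrm{Ext}^{2n-i}(\mc{F},\omega[-2n])$. Therefore
\begin{equation}\label{eq:cd}
R\Gamma_c(\Sigma,-)\text{ has cohomological dimension exactly }2n.
\end{equation}
Next, suppose that $i\colon\Sigma\to U$ is a nowhere dense locally closed immersion into a smooth space. Then $i^!\Lambda\in\D^{\geq1}$, so $n<\dim U$.

Assume first that $Y$ is admissible, and that $A,A'$ come with stratifications and open sets $U,U'$ as in the definition. Put $U''=U\cap U'$. The fiber of $\RHom(A,A')\to\RHom(A|_{U''},A'|_{U''})$ is dual to $R\Gamma_c(Y\setminus U'',A\otimes\DD A')$. We claim that the latter lies in degrees $\leq-2$.

It suffices to check this on the intersection of two strata $\Sigma,\Sigma'$. If they lie outside $U$ and $U'$ respectively, then $A\otimes\DD A'$ lies in degrees $\leq-\dim\Sigma-\dim\Sigma'-2$ there. If $\Sigma\subset U$, then $\Sigma'$ lies outside $U'$, and the second observation gives degrees $\leq-2\dim\Sigma'-2$. The remaining case is symmetric. In each case the claim follows from \eqref{eq:cd}.

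Thus restriction to $U''$ is an isomorphism on $\mathrm{Ext}^{\leq0}$. The same holds with $Y^{\reg}$ in place of $Y$. This proves the first assertion locally, and descent gives it in general.

If $L$ is trivial, comparison with $\Lambda[\dim]$ on $Y^{\reg}$ shows that the trivialization extends to $Y^{\reg}$. Intersection complexes with such a trivialization are unique up to unique isomorphism, and have no negative self-extensions. They therefore descend along a smooth atlas.
\end{proof}

\section{Local Models}
\subsection{A Family of Discs}
Let $\mc{B}$ be the diamond over $F$ whose points over $S=\Spa(R,R^+)$ are the pairs $(\varpi,\lambda)$, where $\varpi\in R$ is a pseudo-uniformizer and $\lambda\in\varpi^2R^{\circ\circ}$. It is the product of a punctured open disc and an open disc, so it is smooth of dimension $2$. Given $S\to\mc{B}$, put
\[ \OO^+=\bigl(\bb{W}(R^+)[\tau]/(\pi-[\varpi]-[\lambda]\tau)\bigr)^\wedge_{[\varpi]},\qquad\OO=\OO^+[1/[\varpi]]. \]
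The ring $\OO^+$ has no $[\varpi]$-torsion, and
\begin{equation}\label{eq:red}
\OO^+/[\varpi]=(R^+/\varpi)[\tau].
\end{equation}
If $\lambda$ is invertible, then $\OO$ is the ring of functions on the disc $|\pi-[\varpi]|\leq|[\lambda]|$ in the adic Fargues--Fontaine curve. If $\lambda=0$, it is the Tate algebra $R^\sharp\langle\tau\rangle$ over the untilt defined by $\pi-[\varpi]$. In all cases $\pi/[\varpi]$ is a unit of $\OO^+$. Hence sections of $\mc{O}_{X_S}(n)$ give elements of $\OO$, and there is a map $\Spec\OO\to X_S$.

A \emph{subdisc} is obtained by substituting $\tau=a+[\epsilon]\tau'$ before completing, where $a\in\bb{W}(R^+)$ and $\epsilon\in R^+\cap R^\times$. Its ring again satisfies \eqref{eq:red}.

A \emph{leg} is an untilt $R^\sharp$ over $E$, together with $\tau^\sharp\in R^{\sharp\circ\circ}$ such that $\pi=\varpi^\sharp+\lambda^\sharp\tau^\sharp$. Legs form a diamond $\Div^1$, which is closed in the product of $\mc{B}$ with the open unit disc over $E$. If $a\in\bb{W}(R^+)$ lifts $\tau^\sharp$, then $\pi-[\varpi]-[\lambda]a$ is primitive of degree one. It follows that the kernel of $\OO^+\to R^{\sharp+}$ is generated by the nonzerodivisor $\tau-a$.

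Let $\Div^d=(\Div^1)^d/S_d$, where the product is over $\mc{B}$ and the quotient is taken in $v$-sheaves. As in \cite[\S VI.1]{FS}, the quotient map is quasi-pro-\'etale, and $\Div^d$ is a partially proper admissible $\mc{B}$-space. A point $D$ of $\Div^d$ is $v$-locally a sum of legs, and we write $I=I_D$ for the product of their ideals. This ideal determines $D$, as one checks on geometric points. The sheaf $\OO/I^m$ on $\Div^d$ is $v$-locally a successive extension of affine lines over untilts. It is therefore admissible and smooth over $\Div^d$.

\begin{lemma}\label{lem:weier}
Let $g\in\OO^+$ reduce modulo $[\varpi]$ to a monic polynomial of degree $e$ with nilpotent lower coefficients. Then $g$ generates the ideal of a unique point of $\Div^e$. The same holds on subdiscs.
\end{lemma}
\begin{proof}
If $e=0$, then $g$ is a unit. Otherwise, the legs on which $g$ vanishes form a closed subspace of a smaller closed disc, and this subspace is proper over $S$. Its fiber over $\Spa(K,\mc{O}_K)$ is nonempty, because $\OO/g$ is then a nonzero Banach ring. So it is a $v$-cover of $S$. On this cover $g=(\tau-a)g'$, where $g'$ satisfies the hypothesis with degree $e-1$. We conclude by induction and descent.
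\end{proof}

From now on fix $d\geq1$ and $m\geq2$. The next lemma says that the zeros of an algebraic function move in a unique way.

\begin{lemma}\label{lem:etale}
Let $S\to\mc{B}$ be affinoid perfectoid, let $Q$ be a quasi-affine \'etale $\OO$-scheme, and let $g\in\mc{O}(Q)$. Let $\mc{Q}\to S$ classify the pairs $D\in\Div^d$, $q\in Q(\OO/I^m)$ such that $g(q)$ generates $I/I^m$. Then $\mc{Q}\to S$ is smooth, and its diagonal is an open immersion. In particular, $\omega_{\mc{Q}/S}=\Lambda$.
\end{lemma}
\begin{proof}
The space $\mc{Q}$ is locally closed in a power of $\OO/I^m$, so it is admissible. Fix a $(K,K^+)$-point of $\mc{Q}$. Write $D=\sum e_lx_l$, with distinct legs $x_l$ cut out by $\tau-[a_l]$. It suffices to find a smooth map $S'\to S$, and a section $S'\to\mc{Q}_{S'}$ which is an open immersion and passes through a lift of our point.

We first work over $K$, on the subdiscs $\tau=[a_l]+[\epsilon]\tau_l$. Every $\alpha\in\OO$ has the form $[c]+(\tau-[a_l])\alpha'$ with $c^\sharp=\alpha(x_l)$. So, on the subdisc, $\alpha-[c]$ is divisible by any given power of $[\varpi]$ once $\epsilon$ is small.

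Near $q(x_l)$, present $Q$ as an open subscheme of a hypersurface $P(y)=0$ on which $P'$ is invertible, and let $q(x_l)$ be given by $y=y_l^\sharp$. For small $\epsilon$, Newton's iteration starting at $[y_l]$ converges to a section $\sigma_l$ of $Q$ over the subdisc. Since $Q$ is \'etale, $\sigma_l$ agrees with $q$ on $me_lx_l$. Thus $g\circ\sigma_l$ vanishes to order exactly $e_l$ at $x_l$. After decreasing $\epsilon$, the subdiscs are disjoint and
\[ g\circ\sigma_l=[c_l]g_l,\qquad c_l\in K^\times,\qquad g_l\equiv\tau_l^{e_l}\pmod{[\varpi]}. \]

Regard the finitely many elements of $K$ that we used as the coordinates of a point in a perfectoid affine space over $S$. The convergence of the iteration, the disjointness and the last display follow from finitely many congruences modulo powers of $[\varpi]$. By \eqref{eq:red} and induction on the exponent, these congruences persist on a rational neighborhood $S'$ of that point. By Lemma \ref{lem:weier}, the $g_l$ and $\sigma_l$ then define a section $S'\to\mc{Q}_{S'}$.

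Consider the locus in $\mc{Q}_{S'}$ where, for each $l$, exactly $e_l$ legs lie in the $l$th open subdisc and $q=\sigma_l$ along them. It is open, because $Q$ is \'etale. On this locus, $g_l$ lies in the ideal of these $e_l$ legs, and so generates it for degree reasons. Hence the locus is the image of our section.
\end{proof}

\subsection{Jets along Divisors}
\begin{definition}\label{def:local}
For an affine $E[t]$-scheme $V$ of finite type, let $\mc{R}(V)\to\mc{B}$ classify the pairs
\[ D\in\Div^d,\qquad z\in V(\OO/I^m),\qquad\text{such that $t(z)$ generates }I/I^m. \]
A \emph{local model} is a clopen subspace of some $\mc{R}(V)$. A map of local models is \emph{algebraic} if it is induced by a map of $E[t]$-schemes.
\end{definition}

The space $\mc{R}(V)$ is locally closed in a power of $\OO/I^m$, so it is admissible of finite $\mathrm{dim.trg}$. The functor $\mc{R}$ preserves fiber products, and $\mc{R}(V)\sqcup\mc{R}(V')$ is clopen in $\mc{R}(V\sqcup V')$.

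\begin{Example}\label{ex:classical}
Let $\mathsf{R}(V)$ be the $E$-scheme classifying a monic polynomial $P(\tau)$ of degree $d$, together with a point of $V$ modulo $P^m$ at which $t$ generates $(P)$. Let $\varpi\in K$ define the untilt $C$. The fiber of $\mc{R}(V)$ at $(\varpi,0)$ is the open subspace of $\mathsf{R}(V)_C^\diamond$ where the roots of $P$ lie in the open unit disc.
\end{Example}

\begin{lemma}\label{lem:factor}
Suppose that $t=u\,s_1^{e_1}\cdots s_k^{e_k}$ on $V$, where $u$ is a unit, $e_l\geq1$ and $\sum e_l=d$. Then the subfunctor of $\mc{R}(V)$ on which each $s_l$ generates the ideal of a leg is clopen.
\end{lemma}
\begin{proof}
We may assume that $D=D_1+\cdots+D_d$ is a sum of legs. At a geometric point, let $\deg s_l$ be the length of $\OO/(I^m,s_l)$. We have $\deg s_l\geq r$ exactly when $s_l$ lies in a product of $r$ of the ideals $I_{D_i}$, and this condition is closed. Since $\sum e_l\deg s_l=d$, each degree is locally constant. The locus where $\deg s_l=1$ has a finite closed cover by the loci $s_l\in I_{D_i}$, and on these $s_l$ generates $I_{D_i}$. The resulting leg is unique, so it descends.
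\end{proof}

In particular, adjoining variables with $t=t_1\cdots t_d$ gives an algebraic $v$-cover of any local model by an \emph{ordered} one, on which each $t_i$ generates the ideal of a leg. If $\eta$ is a monomial in the $t_i$ dividing $t^m$, then the congruence $g\equiv0\pmod\eta$ is the equation $g\,t^m/\eta=0$. Such congruences therefore cut out closed local submodels.

We call $V$ \emph{standard} if it is the subscheme $\{t^m=0\}$ of an affine scheme $W$ \'etale over $\bb{A}^N_E$, where $t$ is any function on $W$ and $|\Lambda^\times|$ divides $N$. Clopen subspaces of $\mc{R}(V)$ are then called standard as well. We do not assume that $t$ defines a smooth map to $\bb{A}^1$, so standard models are usually not smooth over $\Div^d$.

\begin{proposition}\label{prop:smooth}
A standard local model $T$ is smooth over $\mc{B}$, and $\omega_{T/\mc{B}}$ is a shift of $\Lambda$.
\end{proposition}
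\begin{proof}
We may take $T=\mc{R}(V)$. Put $M=md$, and let $\Gamma$ be the Banach--Colmez space of $\mc{O}(M+1)^{\oplus M}$ over $F$. The formula $(c_i)\mapsto\sum_{i<M}c_i\tau^i$ defines a homomorphism $\Gamma\times\Div^d\to\OO/I^m$.

Suppose that $D$ is a sum of legs, and let $D'\subset X_S$ be $m$ times the sum of the corresponding untilts. Then $\OO/I^m$ is an $\mc{O}_{D'}$-module generated by $1,\ldots,\tau^{M-1}$. It is also a successive extension of structure sheaves of divisors of degree one. Hence the kernel of $\mc{O}(M+1)^{\oplus M}\twoheadrightarrow\OO/I^m$ is a vector bundle. It contains $\mc{O}(M+1)^{\oplus M}(-D')$ and $\deg D'=M$, so it has positive slopes. By \cite[\S II.3]{FS}, our homomorphism is surjective, and its kernel $\mc{G}$ is $v$-locally a positive Banach--Colmez space.

Pull back the $N$th power of this homomorphism along $T\to(\OO/I^m)^N$. We obtain a $\mc{G}^N$-torsor $\widetilde T\to T$. Its relative dualizing complex is a shift of the $N$th power of a local system of rank one, so it is constant.

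The fiber of $\widetilde T\to\Gamma^N\times\mc{B}$ over an $S$-point is the space $\mc{Q}$ of Lemma \ref{lem:etale}, for $Q=W\times_{\bb{A}^N}\Spec\OO$ and $g=t$. The smooth group $\Gamma$ has constant dualizing complex. Thus $\widetilde T$ is smooth over $\mc{B}$, with constant dualizing complex. It follows that $T$ is smooth, and that $\omega_{T/\mc{B}}$ becomes constant on $\widetilde T$. Finally, pullback to $\widetilde T$ is fully faithful by \cite[Proposition~V.2.1]{FS}.
\end{proof}

Taking $W=\bb{A}^N$ with $t$ a coordinate, we see that $\Div^d$ is smooth over $\mc{B}$. The following result, which replaces resolution of singularities, is proved in \S\ref{sec:desing}.

\begin{proposition}\label{prop:cover}
For every $V$ there is a map $V_0\to V$, with $V_0$ standard, such that $\mc{R}(V_0)\to\mc{R}(V)$ is a $v$-cover.
\end{proposition}

Apply this successively to the matching objects, which are affine $E[t]$-schemes of finite type. Since $\mc{R}$ preserves fiber products, \emph{every local model has an algebraic $v$-hypercover by standard local models}.

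\section{Constructible Sheaves on Local Models}
In this section, duality and dimensions are relative to $\mc{B}$.

\subsection{The Six Operations}
\begin{definition}
For a local model $Y$, let $\D_c(Y)\subset\D(Y)$ be the thick subcategory generated by the objects $h_!\Lambda$, where $h\colon Y'\to Y$ is an algebraic map of local models.
\end{definition}

\begin{theorem}\label{thm:six}
The objects of $\D_c(Y)$ are bounded and ULA over $\mc{B}$. These categories are stable under $\DD$, $\otimes$ and $\sHom$, and under $h^*,h_*,h_!,h^!$ for algebraic maps $h$. All these operations commute with base change on $\mc{B}$.
\end{theorem}
\begin{proof}
Boundedness is clear, and stability under $h^*$, $h_!$ and $\otimes$ follows from base change. Let $\D_*(Y)$ be the thick subcategory generated by the $a_*\Lambda$, for algebraic maps $a\colon T\to Y$ with $T$ standard. These categories are stable under $*$-pushforward along algebraic maps.

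Call a complex \emph{good} if it is bounded, is ULA over $\mc{B}$, and lies in $\D_*$. By Proposition \ref{prop:descent}, a bounded complex is good if its pullbacks to the terms of an algebraic hypercover are good. Propositions \ref{prop:smooth} and \ref{prop:cover} then show that $\Lambda$ is good on every local model. Hence the constant sheaf on a closed local submodel is good. By excision, so is the extension by zero of the constant sheaf on $Y_0\setminus(Y_1\cup\cdots\cup Y_r)$, for any closed local submodels $Y_i$.

The main point is that $h_!\Lambda$ is good. Passing to the \v{C}ech nerve of an ordered cover, we may assume that $Y$ is ordered. Passing to a summand, we may assume that $Y'$ is cut out by polynomial equations in $(\OO/I^m)^N$ over $Y$. We will compactify the affine factors.

Let $\eta_1,\ldots,\eta_M$ be the list of the $t_i$, each repeated $m$ times, and let $\widehat\OO$ be the $I$-adic completion of $\OO$. Let $\mathrm{Dem}\to Y$ classify chains
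\[ \widehat\OO^2=\mc{L}_0\supset\mc{L}_1\supset\cdots\supset\mc{L}_M \]
in which $\mc{L}_{i-1}/\mc{L}_i$ is an invertible $\OO/\eta_i$-module. This is a tower of $\bb{P}^1$-bundles over untilts, so it is proper. Consider the open subspace where $\mc{L}_M$ surjects onto the first coordinate. There $\mc{L}_i$ is spanned by $(1,z)$ and $(0,\eta_1\cdots\eta_i)$ for a unique $z\in\OO/I^m$, so this subspace is $\OO/I^m$. Thus $h$ factors as
\[ Y'\xrightarrow{\ \iota\ }\mathrm{Dem}^N\xrightarrow{\ \bar h\ }Y, \]
with $\iota$ a locally closed immersion and $\bar h$ proper.

Choose $z_1,\ldots,z_M\in\OO/I^m$, and for each $i$ choose one of the two matrices
\[ g_i=\begin{pmatrix}1&0\\z_i&\eta_i\end{pmatrix}\qquad\text{or}\qquad g_i=\begin{pmatrix}z_i&\eta_i\\1&0\end{pmatrix}. \]
Put $G_i=g_1\cdots g_i$ and $\mc{L}_i=G_i\widehat\OO^2$. These lattices contain $I^m\widehat\OO^2$, so they do not depend on the lifts of the entries. This construction gives a $v$-cover $P\to\mathrm{Dem}^N$ by a local model which is algebraic over $Y$. Two choices define the same chain exactly when $\mathrm{adj}(G_i)G_i'\equiv0\pmod{\eta_1\cdots\eta_i}$ for all $i$. So the terms $p_k\colon P_k\to\mathrm{Dem}^N$ of the \v{C}ech nerve are also local models, algebraic over $Y$.

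On $P_k$, the boundary is the union of the closed submodels on which the first row of one of the matrices $G_M$ vanishes modulo some $t_i$. Homogenize the equations of $Y'$ in each of the $N$ variables, and require them to vanish identically on the column spans of the matrices $G_M$. This defines a closed submodel, which agrees with the preimage of $Y'$ away from the boundary. Hence $p_k^*\iota_!\Lambda$ is good.

By Proposition \ref{prop:descent}, the sheaf $\iota_!\Lambda$ is ULA, and lies in the thick subcategory generated by the $p_{k*}p_k^*\iota_!\Lambda$. Since $\bar h$ is proper, $h_!\Lambda=\bar h_*\iota_!\Lambda$ is good.

We now know that the objects of $\D_c$ are ULA, and that $\D_c\subset\D_*$. For $T$ standard, $a_*\Lambda$ is a shift of $\DD(a_!\Lambda)$ by Proposition \ref{prop:smooth}. Biduality gives $\DD(a_*\Lambda)\in\D_c$. Therefore $\DD(\D_c)\subset\DD(\D_*)\subset\D_c$. The remaining assertions follow from (U2) and the formulas $h_*=\DD h_!\DD$, $h^!=\DD h^*\DD$ and $\sHom(A,B)=\DD(A\otimes\DD B)$.
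\end{proof}

\begin{corollary}\label{cor:pieces}
Let $j\colon\Sigma\to Y$ be a locally closed immersion, and let $U\to Y$ be an algebraic map of local models which factors through a $v$-cover of $\Sigma$. Let $A\in\D(\Sigma)$ satisfy $A|_U\in\D_c(U)$. Then $j_!A$ and $j_*A$ lie in $\D_c(Y)$, and $\DD j_*A=j_!\DD A$.
\end{corollary}
\begin{proof}
Let $g_k\colon U_k\to Y$ be the \v{C}ech nerve. By Proposition \ref{prop:descent}, $A$ is ULA, and $j_*A$ lies in the thick subcategory generated by the $g_{k*}(A|_{U_k})$. So $j_*A\in\D_c$. Its dual lies in the thick subcategory generated by the $g_{k!}\DD(A|_{U_k})$, and hence vanishes outside $\Sigma$. Thus $j_!\DD A=\DD j_*A$ lies in $\D_c$. In particular $\DD A$ also satisfies the hypothesis, and applying the result to $\DD A$ gives $j_!A\in\D_c$.
\end{proof}

\subsection{Stratifications}
Call a sheaf \emph{unipotent} if it is a finite successive extension of constant sheaves $\Lambda$ on clopen subspaces. A locally constant subquotient of such a sheaf is again unipotent. So the bounded complexes with unipotent cohomology form a thick subcategory, which is stable under $\otimes$.

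\begin{definition}
A \emph{cell} in a local model $Y$ is a locally closed subspace $\Sigma$, smooth of pure dimension over $\mc{B}$, together with an algebraic map $U\to Y$ which factors through a $v$-cover of $\Sigma$. It is \emph{adapted} to $A\in\D(Y)$ if $A|_U$ is bounded with unipotent cohomology. In this case $A|_\Sigma$ is lisse.
\end{definition}

A clopen part of a cell is again a cell.

\begin{proposition}\label{prop:cells}
Given finitely many objects of $\D_c(Y)$, there is a stratification of $Y$ by cells adapted to all of them.
\end{proposition}

We first treat a single leg, by the method of N\'eron's smoothening. Fix $n\geq2$. Let $W$ be a smooth affine $E[s]$-scheme with fiber $W_0$ at $s=0$. For $1\leq k\leq n$, let $L_k(W)$ classify a leg with ideal $I$, together with a point of $W(\OO/I^k)$ at which $s$ generates $I/I^k$. This space is smooth over $L_1(W)=\Div^1\times_{\Spd E}W_0^\diamond$, and hence over $\mc{B}$.

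We say that $W$ is \emph{graded} if it carries a $\bb{G}_m$-action for which $s$ has weight one. The units of $\OO/I^n$ then act on $L_n(W)$.

\begin{lemma}\label{lem:oneleg}
Let $W_i'\to W$ be finitely many smooth maps of graded smooth affine $E[s]$-schemes, and let $\mathfrak{a}_i\subset\mc{O}(W'_i)$ be homogeneous ideals. Let $A_i\in\D(L_n(W))$ be the $!$-pushforward of the constant sheaf on the locus $\{\mathfrak{a}_i\subset I^k\}$ in $L_n(W_i')$.

Then $L_n(W)$ has a stratification, stable under units and pulled back from $L_k(W)$, with the following property. For each stratum there is a map $W''\to W$, with $W''$ an equidimensional smooth affine $E[s]$-scheme, such that $L_n(W'')$ maps smoothly onto the stratum with constant relative dimension, and all $A_i$ have unipotent cohomology on $L_n(W'')$.
\end{lemma}
\begin{proof}
Use generic smoothness and Noetherian induction to stratify $W_0$, and the zero loci of the $\mathfrak{a}_i$ in $W'_{i,0}$, by smooth connected $\bb{G}_m$-stable subvarieties. We arrange that each stratum is closed in a homogeneous principal open set, and that each stratum $\Sigma'$ upstairs is smooth over a stratum $\Sigma$ of $W_0$. We also arrange that the algebraic complexes $(\Sigma'\to\Sigma)_!\Lambda$ are lisse.

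Let $W^\Sigma$ be the dilatation of the principal open set along $\Sigma$ \cite[\S3.2]{BLR}. If $\Sigma$ is locally cut out by $s$ and by coordinates $g_1,\ldots,g_c$, then $W^\Sigma$ is obtained by adjoining the functions $g_r/s$. It is graded, and smooth over $E[s]$. In such coordinates one reads off three facts.
\begin{enumerate}
\item[(a)] The map $L_n(W^\Sigma)\to L_n(W)|_\Sigma$ is a torsor under a vector bundle.
\item[(b)] For $k\geq2$, the map $L_n(W^\Sigma)\to L_{k-1}(W^\Sigma)$ factors through $L_k(W)|_\Sigma$.
\item[(c)] The map $W_i'^{\Sigma'}\to W^\Sigma$ is smooth, and $L_n(W_i'^{\Sigma'})$ is a torsor under a vector bundle over $L_n(W'_i)|_{\Sigma'}\times_{L_n(W)}L_n(W^\Sigma)$.
\end{enumerate}

We now use induction on $k$. Suppose that $k=1$. The map $L_n(W_i')\to L_n(W)\times_{W_0^\diamond}W'^\diamond_{i,0}$ is a tower of torsors under vector bundles, and $!$-pushforward commutes with analytification \cite[\S27]{Ecod}. So over $\Sigma$ the complex $A_i$ is an extension of shifts of pullbacks of the complexes $(\Sigma'\to\Sigma)_!\Lambda$. We take the strata $L_n(W)|_\Sigma$. For $W''$ we take an affine \'etale $W^\Sigma$-scheme whose special fiber is a finite \'etale cover trivializing the cohomology sheaves of these complexes.

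Suppose that $k\geq2$. On $W_i'^{\Sigma'}$ we have $\mathfrak{a}_i=s\mathfrak{a}_i'$, and the condition becomes $\mathfrak{a}'_i\subset I^{k-1}$. By (c), the pullback of $A_i$ to $L_n(W^\Sigma)$ is an extension of shifts of complexes of the same kind, with $k-1$ in place of $k$. Induction gives a stratification of $L_n(W^\Sigma)$. By (a) and (b), it descends to the required stratification of $L_n(W)|_\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
It suffices to treat $Y=\mc{R}(V)$ and finitely many generators $h_!\Lambda$, with $h\colon\mc{R}(V')\to\mc{R}(V)$. Choose closed embeddings $V\subset\bb{A}^N$ and $V'\subset\bb{A}^N\times\bb{A}^{N'}$.

Stratify $\Div^d$ by the multiplicities $d=e_1+\cdots+e_r$ of the legs. Each stratum is the quotient of the locus of disjoint legs in $(\Div^1)^r$ by the free action of the permutations preserving the $e_l$. Over this locus, $\OO/I^m=\prod_l\OO/I_l^{me_l}$. The spaces $\mc{R}(V)$ and $\mc{R}(V')$ decompose accordingly, and $h_!\Lambda$ is an external product.

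Consider one factor, with multiplicity $e$ and $n=me$. The corresponding factors of $\mc{R}(V)$ and $\mc{R}(V')$ are defined by polynomial equations, together with the conditions $t\in I^e$ and $t\notin I^{e+1}$. Apply Lemma \ref{lem:oneleg} with $k=n$ to $W=\bb{A}^N_{E[s]}$ and these closed conditions; here $t\in I^e$ is written as $s^{n-e}t\in I^n$. The units act transitively on the fibers of the smooth surjection $L_n(W)\to(\OO/I^n)^N$, so the stratification descends. Its strata are smooth of pure dimension over $\mc{B}$, and each of them meets the factor of $\mc{R}(V)$ in a clopen subspace.

Use the same stratification for equal multiplicities. Take products of strata, intersect them with $\mc{R}(V)$, and divide by permutations. Ordering the products by the sum of their indices shows that we obtain a stratification of $\mc{R}(V)$. Its strata are smooth of pure dimension.

It remains to find the covers. If the factors of a stratum are covered by the $L_{me_l}(W''_l)$, put
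\[ V''=\coprod_l\Spec\mc{O}(W_l''\times_{\bb{A}^N}V)[u^{\pm1}]/(t-us^{e_l}). \]
Let $s_l$ be the function equal to $s$ on the $l$th part and to $1$ elsewhere. Let $U\subset\mc{R}(V'')$ be the clopen subspace given by Lemma \ref{lem:factor}. Then $U$ is a $v$-cover of our stratum, and this cover factors through $\prod_lL_{me_l}(W_l'')$. By the K\"unneth formula, $h_!\Lambda$ has unipotent cohomology on $U$.
\end{proof}

\begin{corollary}\label{cor:trunc}
The category $\D_c(Y)$ is stable under the standard truncation functors.
\end{corollary}
\begin{proof}
On an adapted cell, each cohomology sheaf satisfies the hypothesis of Corollary \ref{cor:pieces}.
\end{proof}

Call a subset of $|Y|$ \emph{constructible} if it is the set of points where some object of $\D_c(Y)$ has nonzero stalk. By Corollary \ref{cor:pieces}, every cell $j\colon\Sigma\to Y$ is constructible. So is its closure, which is the support of $j_*\Lambda$. By Proposition \ref{prop:cells}, finitely many constructible sets are unions of cells of a common stratification. Hence the constructible sets form a Boolean algebra which is stable under closure, and $\D_c$ contains the constant sheaf on each locally closed constructible set.

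The \emph{dimension} of a constructible set is the largest dimension of a nonempty cell in such a decomposition. By \eqref{eq:cd}, it does not depend on the decomposition.

\begin{lemma}\label{lem:frontier}
If $\Sigma$ is a cell of dimension $k$, then $\dim(\overline\Sigma\setminus\Sigma)<k$.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $\mc{K}$ be the cone of $j_!\Lambda\to j_*\Lambda$. Then $\mc{H}^0(\mc{K})$ has nonzero stalk at every point of $\overline\Sigma\setminus\Sigma$. Its dual is the fiber of $j_!\omega_\Sigma\to j_*\omega_\Sigma$, which lies in degrees $\geq1-2k$.

Stratify $\overline\Sigma\setminus\Sigma$ by cells adapted to $\mc{K}$. By induction, the closures of the cells of dimension $<k$ have dimension $<k$. Suppose that these closures do not cover $\overline\Sigma\setminus\Sigma$. Then some nonempty open subset of $\overline\Sigma\setminus\Sigma$ lies in a cell of dimension $k'\geq k$. On this subset $\DD\mc{K}=\mc{K}^\vee\otimes\omega$ is nonzero in degree $-2k'$, which is a contradiction.
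\end{proof}

\subsection{Intersection Complexes and Specialization}
\begin{proposition}\label{prop:IC}
For every local model $Y$ there is an object $A\in\D_c(Y)$ with $A[2]=\IC_Y$. Its restriction to every geometric fiber $Y_b$ over $\mc{B}$ is $\IC_{Y_b}$.
\end{proposition}
\begin{proof}
We follow Deligne's construction \cite[2.1.11]{BBD}. Let $U$ be the union of the interiors of the cells of some stratification. It is constructible, dense, and smooth over $\mc{B}$. We start with $A=\Lambda[\dim U]$ on $U$.

Suppose that $A$ has been constructed on $j\colon Y\setminus Y_k\to Y$ as the restriction of an object of $\D_c(Y)$, where $Y_k$ is closed and constructible of dimension $\leq k$. Then $j_*A\in\D_c(Y)$ by Theorem \ref{thm:six}. Stratify $Y_k$ by cells adapted to $j_*A$. Let $\Sigma$ be the union of the interiors, taken in $Y_k$, of the cells of dimension $k$. By Lemma \ref{lem:frontier}, the set $Y_{k-1}=Y_k\setminus\Sigma$ has dimension $<k$.

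Let $i$ be the inclusion of $\Sigma$ in $Y\setminus Y_{k-1}$. We extend $A$ as the fiber of
\[ j_*A\longrightarrow i_*\tau_{\geq-k}i^*j_*A. \]
By Corollary \ref{cor:trunc}, the extension again comes from $\D_c(Y)$. For it, $i^*A$ is lisse in degrees $<-k$ and $i^!A$ is lisse in degrees $>-k$. Hence $i^*\DD A$ lies in degrees $<-k$. After finitely many steps we obtain $A$ on all of $Y$. Since $\mc{B}$ is smooth of dimension $2$, the complex $A[2]$ satisfies Definition \ref{def:IC}.

All strata are smooth over $\mc{B}$, and duality commutes with base change. So the support conditions also hold on $Y_b$. The pushforward of $\Lambda$ from $U$ has full support and commutes with base change, so $U_b$ is dense in $Y_b$.
\end{proof}

Let $\varpi\in K$ define the untilt $C$. Let $\mc{B}_\varpi$ be the corresponding disc over $K$, with coordinate $\lambda$. Choose a section $\sigma\colon C\to B^+_{\mathrm{dR}}(C)$ of $E$-algebras. Since $\pi-[\varpi]=[\lambda]\tau$ in $\OO$, the section $\sigma$ gives a map
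\[ C[\tau]/\tau^{md}\longrightarrow\OO/\tau^{md} \]
over $\mc{B}_\varpi$. Thus a point $y\in\mathsf{R}(V)(C)$ with $P=\tau^d$ defines a map $y_\sigma\colon\mc{B}_\varpi\to\mc{R}(V)$. Its value at $\lambda=0$ is $y$.

\begin{proposition}\label{prop:path}
For $A\in\D_c(\mc{R}(V))$, all stalks of $y_\sigma^*A$ are isomorphic. In particular, the stalk of $\IC_{\mc{R}(V)}$ at any point of $y_\sigma$ is, up to shift, the stalk at $y$ of the intersection complex of $\mathsf{R}(V)_C$.
\end{proposition}
\begin{proof}
The point $y$ lies in a cell adapted to $A$, with cover $U\subset\mc{R}(V')$. We may enlarge $K$: the section $\sigma$ extends, because field extensions in characteristic zero are formally smooth. So we may assume that $y$ lifts to a point $y'\in\mathsf{R}(V')(C)$ lying in $U$. The map $y'_\sigma$ lifts $y_\sigma$, and it lands in $U$ because $\mc{B}_\varpi$ is connected. Hence $y_\sigma^*A$ is lisse on a connected space. The last assertion follows from Proposition \ref{prop:IC}, Example \ref{ex:classical} and Lemma \ref{lem:unique}.
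\end{proof}

\section{A Jacobian Criterion for Singular Stacks}
\subsection{Proof of the Main Theorem}
We start with the computation underlying \cite{Dr}. Take variables $u=(u_1,\ldots,u_n)$ and $v=(v_1,\ldots,v_c)$, and polynomials $g=(g_1,\ldots,g_c)$ and $h$ in $E[u,v]$. Put
\begin{equation}\label{eq:V}
J=\partial g/\partial v,\qquad J^\dagger=h\,\mathrm{adj}(J),\qquad\delta=h\det J,\qquad V=\Spec E[u,v]/(J^\dagger g).
\end{equation}
We view $V$ as an $E[t]$-scheme by $t=\delta$, and from now on we take $m=3$.

\begin{lemma}\label{lem:newton}
Let $O$ be an $E$-algebra and let $z=(\tilde u,\tilde v)\in O^{n+c}$. Suppose that $f=\delta(z)$ is a nonzerodivisor, and that $(J^\dagger g)(z)\equiv0\pmod{f^3}$. Then there is an affine scheme $N^\circ$, \'etale over $\Spec O[u']$ and isomorphic to it modulo $f$, with the following property. The points of $N^\circ$ in an $O$-algebra without $f$-torsion are the solutions of $g=0$ of the form $(\tilde u+f^3u',\tilde v+f^2v')$ at which $\delta/f$ is invertible.
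\end{lemma}
\begin{proof}
We have $J^\dagger(z)J(z)=f$. Taylor expansion therefore shows that
\[ \Phi(u',v')=f^{-3}J^\dagger(z)\,g(\tilde u+f^3u',\tilde v+f^2v') \]
has coefficients in $O$. Modulo $f$, it is $v'$ plus an affine function of $u'$. Similarly, $\delta/f$ is a polynomial congruent to $1$ modulo $f$. Let $N^\circ$ be the open subscheme of $\{\Phi=0\}$ where $\delta/f$ is invertible. The matrix $\partial\Phi/\partial v'$ is the identity modulo $f$. Away from $f=0$ it is invertible on $N^\circ$, because $\delta$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Reduction to schemes.} Choose an embedding $H\subset\GL_N$. Then $\mc{X}=[Z'/\GL_N]$ for $Z'=\GL_N\times^HZ$. The scheme $Z'$ has a linearized ample line bundle, since both $Z$ and $\GL_N/H$ do. Let $\mathrm{Gr}\to X_F$ be the Grassmannian of rank $N$ quotients $\mc{E}$ of $\mc{O}(-a)^{\oplus r}$, and put
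\[ \widetilde Z=\mathrm{Gr}\times_{B\GL_N}\mc{X}. \]
This scheme is quasi-projective over $X_F$. It is covered by open sets $Z_1\times_EU$, where $U\subset X_F$ is open and $Z_1$ is an affine scheme smooth over $\mc{X}$. Write $\widetilde Z^\circ$ for the preimage of $\mc{X}^\circ$.

The space $\mc{M}_{\widetilde Z}$ is admissible, because the proof of \cite[Proposition~IV.4.21]{FS} does not use smoothness. By \cite[Proposition~4.2]{Ham}, the open subspaces of the $\mc{M}_{\widetilde Z}$ on which $\mc{E}(a)$ has positive slopes form a smooth atlas of $\mc{M}$. In particular, $\mc{M}$ is an Artin $v$-stack; for normal $Z$ this is also shown in \cite{TL}.

If $\tilde s$ lifts $s$, the transitivity triangle gives $H^1(T_{\tilde s})=H^1(T_s)$ and an exact sequence
\[ \mc{E}(a)^{\oplus r}\to H^0(T_{\tilde s})\to H^0(T_s)\to0. \]
So the condition of Definition \ref{def:plus} for $\tilde s$ implies the condition for $s$. The converse holds when $a$ is large. It therefore suffices to prove the theorem for $\mc{M}_{\widetilde Z}$.

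\emph{Step 2: Construction of a chart.} Fix a section $s_0\colon X_K\to\widetilde Z$ satisfying the condition, and let $x_1,\ldots,x_k$ be the points where it leaves $\widetilde Z^\circ$. Choose an open set $Z_i\times U_i$ as above containing $s_0(x_i)$. Choose a closed embedding $Z_i\subset\bb{A}^{n+c}$, where $n$ is the generic rank of $s_0^*\Omega_{\widetilde Z/X_F}$.

The Jacobian matrix of a set of equations for $Z_i$ presents $s_0^*\Omega$ near $x_i$. The least order at $x_i$ of a $c\times c$ minor is the length of the torsion of this module, which is the length of $H^1(T_{s_0})$ at $x_i$. Choose equations $g$ and coordinates $(u,v)$ for which $\det J$ is such a minor. Choose $h$ in the ideal of the preimage of $\partial$, with least order along $s_0$ at $x_i$. Then \eqref{eq:V} gives $\delta_i$ and $V_i$, and the orders $d_i$ of $\delta_i(s_0)$ at $x_i$ satisfy
\[ d_1+\cdots+d_k=d(s_0). \]
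The scheme $\{g=0,\ \delta_i\neq0\}$ is smooth of dimension $n$. Let $Z_i^\circ$ be its connected component through the generic point of $s_0$. Since $Z_i$ is smooth of dimension $n$ at that point, $Z_i^\circ$ is an open subscheme of $Z_i$. It maps into $\mc{X}^\circ$.

Let $\mc{R}_i=\mc{R}(V_i)$, formed with divisors of degree $d_i$. Let $\mc{R}\subset\mc{R}_1\times_F\cdots\times_F\mc{R}_k$ be the open subspace where the $\lambda_i$ are invertible, and the divisors $D_i$ are pairwise disjoint on the curve and lie over $U_i$. Write $D=\sum D_i$. Let $\mc{C}'$ classify a section $s\in\mc{M}_{\widetilde Z}$, together with a point $(D_i,\bar u_i,\bar v_i)_i$ of $\mc{R}$, such that $s(D_i)\subset Z_i\times U_i$ and
\begin{equation}\label{eq:cong}
u(s)\equiv\bar u_i\pmod{I_{D_i}^3},\qquad v(s)\equiv\bar v_i\pmod{I_{D_i}^2}.
\end{equation}

We claim that $\mc{C}'\to\mc{M}_{\widetilde Z}$ is smooth. The congruences force $\delta_i(s)$ to generate $I_{D_i}/I^3_{D_i}$. By Lemma \ref{lem:etale}, applied to the preimage $Q$ of $Z_i\times U_i$ in $\Spec\OO$, the space of such divisors is smooth over $\mc{M}_{\widetilde Z}\times\mc{B}^k$. Given $D_i$, every solution $(\bar u_i,\bar v_i)$ of \eqref{eq:cong} lies in $\mc{R}_i$, because $g(s)=0$ and $J^\dagger J=\delta_i$. These solutions form a torsor under $(I_{D_i}^2/I_{D_i}^3)^c$. This proves the claim.

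Choose $\varpi_i\in K$ such that $\pi-[\varpi_i]$ cuts out $x_i$, and any admissible $\lambda_i\neq0$. Taking $D_i=d_ix_i$ and the truncations of $s_0$ gives a point $c_0\in\mc{C}'$ over $s_0$.

\emph{Step 3: The chart is smooth over $\mc{R}$ near $c_0$.} Let $S\to\mc{R}$ be affinoid perfectoid, with each $D_i$ a sum of legs. On a small affine open subset $\Spec O\subset X_S$ around a point of $D_i$, lift $(\bar u_i,\bar v_i)$ to $z\in O^{n+c}$. After shrinking, $f=\delta_i(z)$ is an equation for $D$. Lemma \ref{lem:newton} gives a smooth $O$-scheme $N^\circ$, and $N^\circ[1/f]$ is the base change of $\{g=0,\ \delta_i\neq0\}$.

Locally $f$ is a product of nonzerodivisors $\xi$ with $O/\xi$ reduced. Each ring $\mc{O}(N^\circ)/\xi$ is then reduced, so $\mc{O}(N^\circ)$ is integrally closed in $\mc{O}(N^\circ)[1/f]$. Hence the component $Z_i^\circ$ extends to a clopen subscheme $N_i\subset N^\circ$. Since $N_i$ has no $f$-torsion, it maps to $Z_i$.

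Glue the schemes $N_i$ to the restriction of $\widetilde Z^\circ$ to $X_S\setminus D$. The universal property in Lemma \ref{lem:newton} shows that the result does not depend on the local choices. We obtain a smooth $X_S$-scheme $N$, with a map to $\widetilde Z_S$.

This map is quasi-affine. Indeed, over $Z_i\times\Spec O$, the scheme $N$ is a quasi-compact open subscheme of the affine scheme $\{\Phi=0\}\times_{\bb{A}^{n+c}}Z_i$. The image of $N|_{D_i}$ is the image of a section over a clopen part of $D_i$, so it is closed in $\widetilde Z_S$. Away from these images, the map is a quasi-compact open immersion. Thus $N$ is quasi-projective over $X_S$, and Theorem \ref{thm:jac} shows that $\mc{M}_N^{\mathrm{sm}}\to S$ is smooth.

A section of $N$ gives a point of $\mc{C}'_S$. Conversely, a $T$-point $s$ of $\mc{C}'_S$ lifts uniquely to $N^\circ$ near $D$. So it lifts uniquely to $N$ over a quasi-compact open subset of $X_T$. The condition that this subset be the whole curve is open on $T$, since the projection from the adic curve to $|T|$ is closed; compare \cite[Proposition~IV.4.22]{FS}.

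Hence $\mc{M}_N^{\mathrm{sm}}$ is open in $\mc{C}'_S$. Its formation commutes with base change in $S$. It therefore descends to an open subspace $\mc{C}\subset\mc{C}'$, and both maps in the diagram
\begin{equation}\label{eq:chart}
\mc{M}_{\widetilde Z}\longleftarrow\mc{C}\longrightarrow\mc{R}_1\times_F\cdots\times_F\mc{R}_k
\end{equation}
are smooth.

We must check that $c_0\in\mc{C}$. For a geometric point $s$ of $\mc{M}_N$, put $\mc{T}=(s^*T_{N/X_S})(3D)$. Near $D_i$, the bundle $\mc{T}^\vee$ has the basis $f^3du'=du$. So $\mc{T}^\vee$ embeds in $s^*\Omega_{\widetilde Z/X_F}$. The cokernel $\mc{F}$ is supported on $D$, and near $D_i$ it is a quotient of the module presented by $J(s)$. Dualizing gives
\[ 0\to H^0(T_s)\to\mc{T}\to\mc{E}xt^1(\mc{F},\mc{O})\to H^1(T_s)\to0. \]
Let $e$ be the colength of $H^0(T_s)$ in $\mc{T}$. Then $e+\deg H^1(T_s)$ is at most the total order of $\det J(s)$ along $D$. The degree of $s^{-1}(\partial)$ is at most the total order of $h(s)$ along $D$. Adding these gives
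\[ e+d(s)\leq\deg D=d(s_0). \]
The point $c_0$ lies in $\mc{M}_N$ by construction, and for it we get $e=0$. So $s_0^*T_{N/X_S}=H^0(T_{s_0})(-3D)$ has positive slopes, and $c_0\in\mc{C}$.

\emph{Step 4: Openness, and parts (1) and (2).} For any point $s$ of $\mc{C}$, the slopes of $\mc{T}$ exceed $3d(s_0)$. So the slopes of $H^0(T_s)$ exceed $3d(s_0)-e\geq3d(s)$. The image of $\mc{C}$ is thus an open neighborhood of $s_0$ inside $\mc{M}^+$. Hence $\mc{M}^+$ is open, and the spaces $\mc{C}$ form a smooth atlas of it.

By Theorem \ref{thm:six}, the constant sheaf on $\mc{R}_i$ is ULA over $\mc{B}$, and hence over $F$. Consider the locus in $\mc{R}_i$ where the image of $D_i$ meets the preimage of $\partial$. On an ordered cover, it is a finite union of closed local submodels. By Corollary \ref{cor:pieces} and Theorem \ref{thm:six}, the $!$- and $*$-extensions of $\Lambda$ from its complement lie in $\D_c(\mc{R}_i)$. By (U2) and smooth base change, the external products of these complexes pull back to $j_!\Lambda$ and $j_*\Lambda$ on $\mc{C}$. Now (U1) gives part (1).

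The external product of the complexes $\IC_{\mc{R}_i}$ of Proposition \ref{prop:IC} pulls back to a shifted intersection complex on $\mc{C}$. So Lemma \ref{lem:unique} gives part (2).

\emph{Step 5: The stalks.} The completed local ring at $x_i$ is $\varprojlim\OO/\tau^r$. A coefficient field in it is a section $\sigma$ as in Proposition \ref{prop:path}. A change of uniformizer is an automorphism of the classical arc space, so we may use $\tau$. Write $\gamma\in Z_i(C[[\tau]])$ for the arc given by $s_0$, which lifts $\gamma_i$. Let $y\in\mathsf{R}(V_i)(C)$ be its truncation modulo $\tau^{3d_i}$. The image of $c_0$ in $\mc{R}_i$ is $y_\sigma(\lambda_i)$. By \eqref{eq:chart} and Proposition \ref{prop:path}, it only remains to see that $(\mathsf{R}(V_i)_C,y)$ satisfies \eqref{eq:model}.

This is Drinfeld's argument. Let $A$ be a local $C$-algebra with nilpotent maximal ideal and residue field $C$. Consider the pairs of deformations of $\gamma$ and of $y$ over $A$ which satisfy \eqref{eq:cong}. A deformation of $\gamma$ determines the polynomial $P$, by Weierstrass preparation applied to $\delta_i$. As in Step 2, it then determines the deformation of $y$ up to $cd_i$ free parameters.

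Conversely, fix the deformation of $y$. Lemma \ref{lem:newton}, with $O=A[[\tau]]$, shows that the compatible solutions of $g=0$ are freely parametrized by the deformations of $u'\in C[[\tau]]^n$. These solutions lie in $Z_i$, because the one-point scheme $\Spec A((\tau))$ maps to $Z_i^\circ$. Comparing the two descriptions gives \eqref{eq:model}.
\end{proof}

\subsection{Applications}
In the examples from the Langlands program listed in the introduction, the slope condition disappears.

\begin{corollary}\label{cor:orbit}
Suppose that $Z$ is reduced, and that $Z^\bullet\subset Z$ is an $H$-stable open subscheme on which $H$ acts transitively on geometric points. Let $\mc{M}^\bullet\subset\mc{M}$ be the stack of maps which generically land in $[Z^\bullet/H]$. Then all conclusions of Theorem \ref{thm:main} hold on $\mc{M}^\bullet$, with $\partial=Z\setminus Z^\bullet$.
\end{corollary}
\begin{proof}
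At the generic point of the curve, $H^0(T_s)$ is the cokernel of the map from the Lie algebra of $H$ to the tangent space of $Z^\bullet$. This cokernel vanishes in characteristic zero. So $H^0(T_s)$ is torsion, and $\mc{M}^+=\mc{M}^\bullet$.
\end{proof}

\begin{Example}
Let $G$ be a connected reductive group over $E$. Corollary \ref{cor:orbit} applies in the following cases.
\begin{enumerate}
\item $Z$ is an affine spherical $G$-variety, and $H$ is $G$ or a Borel subgroup. We obtain the analogues of the global and Zastava models of Sakellaridis--Wang \cite{SW}.
\item $Z$ is a reductive monoid with unit group $G$, and $H=G\times G$, as in \cite{BNS}.
\item $P=MU$ is a parabolic subgroup, $Z$ is the affine closure of $G/U$, and $H=G\times M$. If the derived group of $G$ is simply connected, this gives Drinfeld's compactification.
\end{enumerate}
In each case the intersection complex exists over the Fargues--Fontaine curve, and computing its stalks is a problem about algebraic varieties in characteristic zero. With rational coefficients, that problem is the subject of \cite{BFGM,BNS,SW}.
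\end{Example}

As on $\Bun_P$, the dualizing complex of the smooth locus can involve a modulus character, so self-duality requires a twist.

\begin{corollary}
Let $L$ be a local system of rank one on $\mc{M}^+$ such that $L^{\otimes2}$ restricts to $\omega[-2\dim]$ on the smooth locus. Then $\IC\otimes L$ is Verdier self-dual.
\end{corollary}
\begin{proof}
The complex and its dual are intersection complexes with isomorphic restrictions to the smooth locus. Apply Lemma \ref{lem:unique}.
\end{proof}

\section{A Desingularization Argument}\label{sec:desing}
It remains to prove Proposition \ref{prop:cover}. We use the following steps of the proof of Popescu's theorem, in the form given in \cite{Stacks}. They do not require the target ring to be Noetherian, a point which is also exploited in \cite{Tang}. Let $A_0$ be a Noetherian ring, let $A\to O$ be a map of $A_0$-algebras with $A$ of finite type, and let $x\in A_0$ be a nonzerodivisor on $A_0$ and on $O$.
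\begin{enumerate}
\item[(P1)] Suppose that $A[1/x]$ is smooth over $A_0$. After replacing $A$ by an $A$-algebra of finite type which retracts onto $A$, some power of $x$ is strictly standard in $A$ (Tags 07CE and 07EZ).
\item[(P2)] A flat ring map which is ind-smooth modulo a nilpotent ideal of the base is ind-smooth (Tag 07CM).
\item[(P3)] Suppose that $x$ is strictly standard in $A$, and that $A/x^8\to O/x^8$ factors through a smooth $A_0/x^8$-algebra. Then $A\to O$ factors through a smooth $A_0$-algebra (Tags 07F0 and 07EU).
\end{enumerate}

\begin{lemma}\label{lem:popescu}
Let $O$ be an $E$-algebra, and let $\xi_1,\ldots,\xi_d\in O$ be nonzerodivisors such that each $O/\xi_i$ is a valuation ring or zero. Let $B\to O$ be a map from an $E$-algebra of finite type. Suppose that some $b\in B$ maps to $\xi_1\cdots\xi_d$, and that $B[1/b]$ is smooth over $E$. Then $B\to O$ factors through a smooth $E$-algebra.
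\end{lemma}
\begin{proof}
First let $d=1$. Put $A_0=E[x]$ and $A=B[x,w]/(x-bw)$, and map $A$ to $O$ by $x\mapsto\xi_1$ and $w\mapsto1$. Then $A[1/x]=B[1/b][x^{\pm1}]$ is smooth over $A_0$. By (P1), we may assume that some $x^c$ is strictly standard.

A valuation ring containing $E$ is ind-smooth over $E$, by resolution of singularities and the valuative criterion. The ring $O/x^{8c}$ is flat over $A_0/x^{8c}$, so it is ind-smooth over it by (P2). Now (P3), applied to $x^c$, gives the result.

In general put $g=\xi_2\cdots\xi_d$. The case $d=1$ gives a factorization $B\to P\to O[1/g]$ with $P$ smooth. Extend the second map to $P[y^{\pm1}]$ by $y\mapsto g$. Choose generators $p_i$ of $P$ and an integer $r$ such that all $y^rp_i$ map into $O$. Let $B'\subset P[y^{\pm1}]$ be generated by the image of $B$, by $y$ and by the $y^rp_i$. Then $B\to O$ factors through $B'$, and $B'[1/y]=P[y^{\pm1}]$ is smooth. We conclude by induction on $d$.
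\end{proof}

\begin{lemma}\label{lem:uniform}
Given $V$, there is a map $V_0\to V$, with $V_0$ standard, which has the following property. Let $O$ be a local ring as in Lemma \ref{lem:popescu}, and put $f=\xi_1\cdots\xi_d$. Then every $z\in V(O/f^m)$ with $t(z)=f$ lifts to $V_0(O/f^m)$.
\end{lemma}
\begin{proof}
Write $\mc{O}(V)=E[t,x]/(g_1,\ldots,g_r)$. A point $z$ as in the statement lifts to a map
\[ B=E[t,x,y]/(g_i-t^my_i)_i\longrightarrow O,\qquad t\mapsto f. \]
The ring $B[1/t]$ is smooth, so this map factors through a smooth algebra $P$ by Lemma \ref{lem:popescu}. Since $O$ is local, we may assume that $W=\Spec P$ is \'etale over an affine space. Then $\Spec P/t^m$ maps to $V$, and $z$ lifts to it.

The hypotheses on $(O,\xi_1,\ldots,\xi_d,z)$ are first order conditions in the language of $E$-algebras. So is the existence of a lift to a given $\Spec P/t^m\to V$. By the compactness theorem, finitely many schemes $W$ suffice for all $(O,\xi_1,\ldots,\xi_d,z)$. Multiply them by affine spaces so that they have a common dimension divisible by $|\Lambda^\times|$, and take their disjoint union.
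\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Take $V_0$ as in Lemma \ref{lem:uniform}. Every affinoid perfectoid space over $\mc{B}$ has a $v$-cover by a product of points
\[ S=\Spa(R,R^+),\qquad R^+=\prod_{\alpha\in\mc{I}}K_\alpha^+,\qquad R=R^+[1/\varpi]. \]
So it suffices to lift a point $(D,z)\in\mc{R}(V)(S)$ for which $D$ is a sum of legs. The corresponding untilts have the form $R^{\sharp_i}=(\prod_\alpha K_\alpha^{\sharp_i+})[1/\pi]$.

Subsets of $\mc{I}$ give idempotents in $\OO$, so we may localize at an ultrafilter on $\mc{I}$. The localization of $R^{\sharp_i}$ is an ultraproduct of valuation rings with $\pi$ inverted, and is therefore a valuation ring. The spectrum of the localization of $\OO/I^m$ is thus a union of $d$ closed local subschemes. Two of these are either disjoint or have the same closed point. Hence this localization is a finite product of local rings.

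Each factor has the form $O/f^m$, where $O$ is a local ring of $\OO$ and $f$ lifts $t(z)$. The element $f$ is a unit times $\prod(\tau-a_i)$. Each $\tau-a_i$ is a nonzerodivisor, and $O/(\tau-a_i)$ is a valuation ring or zero. So Lemma \ref{lem:uniform} lifts $z$ to $V_0$ over each factor.

By finite presentation, the lift is defined over some subset of $\mc{I}$ belonging to the ultrafilter. The space of ultrafilters is compact, so $\mc{I}$ has a finite partition into subsets over which $z$ lifts. These lifts together give a point of $\mc{R}(V_0)(S)$.
\end{proof}

\begin{thebibliography}{BFGM}
\bibitem[Ban]{Ban} K.~Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, arXiv:2310.16244.
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8 (2002).
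\bibitem[BG]{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[BH]{BH} B.~Bhatt and D.~Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).
\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o and Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. 138 (2016).
\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.
\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GK]{GK} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. 10 (2000).
\bibitem[Ham]{Ham} L.~Hamann, \emph{A Jacobian criterion for Artin $v$-stacks}, arXiv, 2022, corrected version.
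\bibitem[HHS]{HHS} L.~Hamann, D.~Hansen and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HM]{HM} C.~Heyer and L.~Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.
\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
\bibitem[Sch]{Ecod} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, chapter ``Smoothing Ring Maps''.
\bibitem[SW]{SW} Y.~Sakellaridis and J.~Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Tan]{Tang} L.~Tang, \emph{Slicing criterion for ind-smooth ring maps}, arXiv:2404.17988.
\bibitem[TL]{TL} Y.~Takaya and M.~Lin, \emph{Categorification of local relative Langlands duality}, arXiv:2601.02258.
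\end{thebibliography}
\end{document}
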